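\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[vlined, ruled, linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newcommand{\softO}{\widetilde{O}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lev}{lev}
\newcommand{\E}{\mathbb{E}}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Sparse Approximate Shortest-Path Trees and Roundtrip Spanners under Multiple Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a directed graph with $n$ vertices, edge weights in $[1,W]$, and a source $s$. We show that, for all $f\ge 1$ and $0<\epsilon\le 1$, some subgraph of $G$ with $n\cdot\big(\frac{f\log (nW)}{\epsilon}\big)^{O(f)}$ edges preserves every distance from $s$ within a factor $1+\epsilon$ after the failure of any $f$ edges or vertices. For edge failures in undirected graphs we also remove the dependence on $W$. Hence near-linear size and stretch arbitrarily close to $1$ are compatible for every constant number of failures. This was known only for one failure, and it answers a question of Bil\`o, Gual\`a, Leucci, and Proietti (STACS 2016).
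We then extend the construction to all pairs of vertices and obtain, for every integer $1\le k\le\log n$, a fault-tolerant \emph{roundtrip spanner} with stretch $2k+\epsilon$ and $n^{1+1/k}\cdot\big(\frac{f\log (nW)}{\epsilon}\big)^{O(f)}$ edges. For fixed $f$ and $\epsilon<1$, this size is optimal up to polylogarithmic factors under the girth conjecture.
Finally, we show that in the directed single-source problem a factor $2^f\epsilon^{-1}\log W$ is unavoidable.
\end{abstract}

\section{Introduction}
A shortest-path tree keeps all the distances from a source with fewer than $n$ edges, but one failure can disconnect it. The usual remedy is to select, in advance, a larger subgraph that contains good paths whichever components fail. If the paths must be exactly shortest, then nothing can be saved in weighted graphs: a single failure already forces $\Omega(n^2)$ edges \cite{DTCR08}. If any path will do, then $O(2^fn)$ edges tolerate $f$ failures, even in directed graphs \cite{BCR18}. The subject of this paper lies between these two requirements. We ask for paths that are \emph{almost} shortest, and we show that for every fixed $f$ they cost only a polylogarithmic factor more than reachability.

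\subsection{Related work.}
Let $G$ be a weighted $n$-vertex graph with a source $s$. A subgraph $H$ of $G$ is an \emph{$f$-fault-tolerant $\alpha$-approximate shortest-path tree} ($f$-FT $\alpha$-ASPT) if
\[
d_{H-F}(s,t)\le \alpha\cdot d_{G-F}(s,t)
\]
for every vertex $t$ and every set $F$ of at most $f$ edges and vertices. We write EFT in place of FT when only edges may fail. The \emph{size} of $H$ is its number of edges, and $\alpha$ is its \emph{stretch}.

The case $f=1$ is well understood. In undirected graphs, the constructions of stretch $3$ in \cite{NPW03,BK13} were followed by a $(1+\epsilon)$-ASPT of size $O(\epsilon^{-2}n\log n)$ \cite{BGLP14}. For directed graphs with weights in $[1,W]$, Baswana, Choudhary, Hussain, and Roditty \cite{BCHR20} obtained size $\softO(\epsilon^{-1}n\log W)$ and proved that this is optimal up to logarithmic factors.

Less is known for several failures. In undirected unweighted graphs, Parter and Peleg \cite{PP14} gave an $f$-EFT structure of size $O(fn)$ with stretch $3(f+1)$ and an additive error of $(f+1)\log n$. Bil\`o, Gual\`a, Leucci, and Proietti \cite{BGLP16multi} improved this to an $f$-EFT $(2f+1)$-ASPT of size $O(fn)$ for undirected real-weighted graphs. They also ruled out size $\softO(n)$ with stretch arbitrarily close to $1$ when $f\ge\log n$, and they posed the case of constant $f>1$ as an open problem. As far as we know, $2f+1$ has remained the best stretch at near-linear size for constant $f\ge2$, and for directed weighted graphs no subquadratic $(1+\epsilon)$-ASPT was known even for $f=2$.

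In directed graphs, the distances between all pairs cannot be approximated by a sparse subgraph. One considers instead the \emph{roundtrip distance} $\rt_G(u,v)=d_G(u,v)+d_G(v,u)$. We call $H$ an \emph{$f$-FT $\alpha$-roundtrip spanner} if $\rt_{H-F}(u,v)\le\alpha\cdot\rt_{G-F}(u,v)$ for all $u$, $v$, and $F$ as above. Without failures, Roditty, Thorup, and Zwick \cite{RTZ08} achieved stretch $2k+\epsilon$ with $\softO(n^{1+1/k})$ edges for fixed $\epsilon$, and Cen, Duan, and Gu \cite{CDG20} lowered the stretch to $2k-1$. With failures, even a finite stretch, which amounts to preserving the strongly connected components, is hard to obtain. For that problem the bound $\softO(f2^fn^{2-1/f})$ of \cite{CC20} was only recently reduced to $O(f4^fn\log n)$, by Hoppenworth, Saranurak, and Wang \cite{HSW25}. We know of no earlier subquadratic roundtrip spanner of constant stretch that tolerates two failures in weighted directed graphs.

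\subsection{Our results.}
Our first result is an $f$-FT $(1+\epsilon)$-ASPT of size $n\cdot\big(\frac{f\log (nW)}{\epsilon}\big)^{O(f)}$ for every directed or undirected graph with weights in $[1,W]$ (Theorem~\ref{thm:aspt}). For fixed $\epsilon$ and polynomial weights, the size is $\softO(n)$ when $f$ is constant, and it is $n^{1+o(1)}$ as long as $f=o(\log n/\log\log n)$. In the setting of \cite{BGLP16multi}, namely edge failures in undirected graphs with arbitrary real weights, we obtain size $n\cdot\big(\frac{f\log n}{\epsilon}\big)^{O(f)}$ (Theorem~\ref{thm:undirected}). This answers the question of that paper in the affirmative.

Our second result is an $f$-FT $(2k+\epsilon)$-roundtrip spanner of size $n^{1+1/k}\cdot\big(\frac{f\log (nW)}{\epsilon}\big)^{O(f)}$ (Theorem~\ref{thm:roundtrip}). Thus the fault-free trade-off of \cite{RTZ08} survives any constant number of failures, up to polylogarithmic factors. In particular, stretch $O(\log n)$ is possible at near-linear size.

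Our starting point is an idea from the single-failure distance oracle of Bil\`o, Gual\`a, Leucci, and Proietti \cite{BGLP16oracle}. That oracle records a replacement path to a vertex only if no recorded path can be reused at a small loss, and it turns out that each vertex needs few records. The proof scans the failing edges in preorder, so that earlier paths stay usable and the recorded lengths decrease geometrically. With several failures no such order is available. We prove a \emph{switching lemma} that needs none: among sufficiently many paths to a vertex, each avoiding its own failures, one can finish along another and lengthen the replaced part by a factor of at most $1+\delta$. The lemma can be read as a metric relative of the anti-isolation lemma \cite{PW18,HSW25}. It classifies the points of a path by their rounded distance from its end, as is done in \cite{CCFK17}.

This local statement does not yet give a subgraph. If we use it to prune the incoming edges of one vertex after another, a substitute path may itself be pruned later, and the loss can compound $n$ times. We therefore maintain one path for every target and failure set, and we work in rounds. In each round we buy a random sample of the current paths and reroute all paths onto the sample. The sampling argument behind Clarkson's algorithm \cite{Cla95,GW01} shows that the sample size can double from round to round at the same cost per vertex. Hence there are $O(f\log n)$ rounds, and the factor $1+\delta$ is paid once per round.

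Section~\ref{sec:lower} discusses optimality. In directed graphs an ASPT may need $\Omega(\min\{n^2,2^f\epsilon^{-1}n\log W\})$ edges, so size $n^{1+o(1)}$ requires $f=o(\log n)$. Three gaps remain. We do not know whether the exponent of the logarithmic factors must grow with $f$. Our roundtrip stretch is $2k+\epsilon$, whereas $2k-1$ is known without failures. Lastly, our algorithms take $n^{O(f)}$ expected time, which is polynomial only for constant $f$.

\subsection{Other related results.}
In unweighted graphs, exact distances from a source admit subquadratic structures. The optimal size is $\Theta(n^{3/2})$ for one edge failure \cite{PP13} and $\Theta(n^{5/3})$ for two \cite{Par15}; see \cite{BGPV17} for more failures. Fault-tolerant all-pairs spanners of general undirected graphs were introduced in \cite{CLPR09}, and tight bounds for vertex failures appear in \cite{BP19}. These constructions use the fact that it suffices to approximate each edge separately, which has no counterpart in our two problems.

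A parallel line of work studies oracles, which report distances and need not be subgraphs. Das and Gupta \cite{DG26} gave a $(1+\epsilon)$-approximate single-source oracle of size $\softO(n^{3/2})$ for two edge failures in undirected graphs. For all-pairs oracles and labels under many failures we refer to \cite{CCFK17,HLRS26,Lon26}, and for recent work on fault-free roundtrip distances to \cite{CL26}.

\subsection{Notation}
Unless otherwise stated, $G=(V,E,w)$ is directed, its weights lie in $[1,W]$, and $n\ge4$, $f\ge1$, $0<\epsilon\le1$. Logarithms are binary by default. Input graphs are simple. However, Sections~\ref{sec:switch} and~\ref{sec:alg} only use that $|V|\le n$ and $|V|+|E|\le n^2$, and they allow parallel edges.

An \emph{element} is a vertex or an edge, and a \emph{failure set} is a set of at most $f$ elements. There are at most $(n^2+1)^f\le n^{3f}$ failure sets. We put
\[
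R=\lceil(3f+2)\log n\rceil .
\]
A \emph{walk} $P$ is an alternating sequence of vertices and edges, and $w(P)$ is its length. It is \emph{nontrivial} if it has an edge, it is a \emph{path} if it repeats no vertex, and it \emph{avoids} $F$ if none of its elements is in $F$. We write $P[x,y]$ for a subpath and $\circ$ for concatenation. Subgraphs contain all the vertices. While a subgraph $H$ is being built, the edges of $G$ that are not yet in $H$ are called \emph{missing}.

Each construction fixes a parameter $0<\delta\le1$. The \emph{level} of a walk $P$ with $1\le w(P)\le 2nW$ is $\lev(P)=\lfloor\log_{1+\delta}w(P)\rfloor$. There are at most
\[
B=\lfloor\log_{1+\delta}(2nW)\rfloor+1=O(\delta^{-1}\log(nW))
\]
levels, and $\lev(Q)\le\lev(P)$ implies $w(Q)\le(1+\delta)w(P)$.

\section{The \texorpdfstring{$f$-FT $(1+\epsilon)$-ASPT}{f-FT (1+epsilon)-ASPT}}
We first bound the number of walks to a vertex that cannot substitute for one another. We then use this bound to build the subgraph, and at the end we remove the dependence on $W$ in the undirected case.

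\subsection{The switching lemma}\label{sec:switch}
A \emph{route} is a pair $(P,F)$ in which $P$ is a nontrivial walk that avoids the set of elements $F$. A walk $Q$ with the same last vertex as $P$ \emph{serves} the route $(P,F)$ if there are nontrivial suffixes $P'$ of $P$ and $Q'$ of $Q$, with the same first vertex, such that
\[
Q' \text{ avoids } F \qquad\text{and}\qquad w(Q')\le(1+\delta)\,w(P').
\]
A walk counts as a suffix of itself. A family of routes $(P_i,F_i)_{i\in I}$ is \emph{independent} if $P_j$ does not serve $(P_i,F_i)$ for any two distinct indices $i$ and $j$. For an integer $q\ge0$ we define
\[
g(q)=B\cdot(32B)^q\,(q!)^2 .
\]

The walks in the next lemma need not be shortest. This matters because we will apply it to paths that have already been rerouted.

\begin{lemma}\label{lem:switch}
Let $(P_i,F_i)_{i\in I}$ be a finite independent family of routes in any directed graph with non-negative weights. Suppose that all the walks have the same first vertex and the same last vertex, that all their nontrivial suffixes have length in $[1,2nW]$, and that $|F_i|\le q$ for all $i$. Then $|I|\le g(q)$.
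\end{lemma}
\begin{proof}
Call such a family \emph{uniform} if all its walks have the same level. It suffices to prove that a uniform family has at most $N_q=(32B)^q(q!)^2$ members. In a uniform family, $P_j$ contains an element of $F_h$ whenever $h\ne j$, since otherwise the whole of $P_j$ could replace $P_h$. This proves the bound $N_0=1$.

Let $q\ge1$ and $N=|I|$. We may assume $N\ge16q$, and we set $M=N/(8q)\ge2$. We will find a uniform independent family with at least $N/(32q^2B)$ members and at most $q-1$ failures per route. Since $N_q=32q^2B\,N_{q-1}$, the lemma then follows by induction.

\medskip\noindent\emph{Stops and ranks.}
For $h\neq j$, the \emph{$h$-stop} of $P_j$ is the last position of $P_j$ occupied by an element of $F_h$. Let $a_j(h)$ be that element. It is not the common last vertex, because this vertex lies on $P_h$. Let $S_j(h)$ be the suffix of $P_j$ that begins at the $h$-stop; if $a_j(h)$ is an edge, the suffix begins at its tail and includes the edge. Thus $S_j(h)$ is nontrivial. Put $b_j(h)=\lev(S_j(h))$.

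Let $\rk_j(h)$ be the number of indices $i\ne j$ such that the $i$-stop of $P_j$ comes strictly after the $h$-stop. Each such $i$ has $\rk_j(i)<\rk_j(h)$. Moreover, every $i$ with $b_j(i)<b_j(h)$ is counted in $\rk_j(h)$. Independence gives the following property.

\begin{quote}
$(\star)$ If $i,j,h$ are distinct, $a_j(h)=a_i(h)$, and $b_j(h)\le b_i(h)$, then the $i$-stop of $P_j$ comes strictly after its $h$-stop.
\end{quote}

Indeed, $S_j(h)$ and $S_i(h)$ have the same first vertex and $w(S_j(h))\le(1+\delta)w(S_i(h))$. Since $P_j$ does not serve $(P_i,F_i)$, the suffix $S_j(h)$ contains an element of $F_i$. The element $a_j(h)$ lies on $P_i$, and so does its tail if it is an edge. Neither of them is in $F_i$, so the element of $F_i$ occurs after the $h$-stop.

\medskip\noindent\emph{Choosing a failure to discard.}
Let $\beta_j=\max\{b_j(h):\rk_j(h)<N/8\}$. Fewer than $N/8$ indices $h$ satisfy $b_j(h)<\beta_j$, as they are all counted in the rank of a maximizer. Let $\beta$ be a median of the values $\beta_j$, so that both
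\[
I^+=\{j:\beta_j\ge\beta\}\qquad\text{and}\qquad I^-=\{j:\beta_j\le\beta\}
\]
have at least $N/2$ members. There are fewer than $|I^+|N/8$ pairs $(i,h)$ with $i\in I^+$, $h\neq i$, and $b_i(h)<\beta$. Hence fewer than $N/4$ indices $h$ are the second entry of at least $|I^+|/2$ such pairs. Remove these indices from $I^-$ and call the remaining set $J$. Then $|J|>N/4$.

For each $h\in J$, more than $|I^+|/2-1\ge N/4-1$ indices $i\ne h$ satisfy $b_i(h)\ge\beta$. So we can choose $x_h\in F_h$ such that the set
\[
Y_h=\{i\in I\setminus\{h\}: a_i(h)=x_h,\ b_i(h)\ge\beta\}
\]
has more than $(N/4-1)/q\ge 2M-1\ge M+1$ members. We claim that
\begin{equation}\label{eq:discard}
j,h\in J,\quad j\ne h,\quad \rk_j(h)<M\qquad\Longrightarrow\qquad a_j(h)\ne x_h .
\end{equation}
To see this, note that $\rk_j(h)<N/8$ gives $b_j(h)\le\beta_j\le\beta$. If $a_j(h)=x_h$, then $(\star)$ applies to every $i\in Y_h\setminus\{j\}$. This gives $\rk_j(h)>M$, a contradiction.

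\medskip\noindent\emph{The smaller family.}
For every $j$, at least $M$ indices $h$ satisfy $\rk_j(h)<M$: take the $\lceil M\rceil\le N-1$ indices whose stops on $P_j$ are latest. Thus there are at least $NM/4$ pairs $(j,h)\in J\times I$ with $j\neq h$ and $\rk_j(h)<M$. The triple $(h,a_j(h),b_j(h))$ takes at most $NqB$ values. Consequently there are an index $h$ and a set $J'\subseteq J\setminus\{h\}$ with
\[
|J'|\ge\frac{M}{4qB}=\frac{N}{32q^2B}
\]
such that all $j\in J'$ have $\rk_j(h)<M$, the same element $a_j(h)$, and the same level $b_j(h)$.

Let $i,j\in J'$ be distinct. By $(\star)$ we have $\rk_j(i)<\rk_j(h)<M$, and so $a_j(i)\ne x_i$ by \eqref{eq:discard}. In other words, the last element of $F_i$ on $P_j$ belongs to $F_i\setminus\{x_i\}$. Therefore every suffix of $P_j$ that avoids $F_i\setminus\{x_i\}$ also avoids $F_i$. It follows that the routes
\[
\big(S_j(h),\,F_j\setminus\{x_j\}\big),\qquad j\in J',
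\]
are independent. Their walks have the same first vertex, last vertex, and level, and each route has at most $q-1$ failures. This is the family we wanted.
\end{proof}

\subsection{The construction algorithm}\label{sec:alg}
Let $P$ be a path from $x$ to $y$ that avoids $F$, and let $\mathcal Q$ be a set of paths. A vertex $z\ne x$ of $P$ is \emph{covered} by $\mathcal Q$ if some $Q\in\mathcal Q$ contains $z$ and the prefix of $Q$ ending at $z$ serves $(P[x,z],F)$. The loss in a switch is proportional to the length of the replaced part. For this reason all the covered vertices can be handled at the price of a single factor $1+\delta$.

\begin{lemma}\label{lem:reroute}
Suppose that the paths of $\mathcal Q$ are contained in $H$. In polynomial time we can find a path $P^*$ from $x$ to $y$ that avoids $F$, has length at most $(1+\delta)w(P)$, and has the following property: every missing edge of $P^*$ is an edge of $P$ whose head is not covered by $\mathcal Q$.
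\end{lemma}
\begin{proof}
We build a walk backwards, starting from $z=y$ and stopping when $z=x$. If $z$ is not covered, we prepend the edge of $P$ that enters $z$ and move to its tail. If $z$ is covered, there are a vertex $z'$ that precedes $z$ on $P$ and a path from $z'$ to $z$ in $H-F$ of length at most $(1+\delta)w(P[z',z])$. We prepend this path and move to $z'$. The portions of $P$ treated in different steps are edge disjoint, so the walk has all the required properties, except that it may repeat vertices. Removing its cycles yields $P^*$.
\end{proof}

We say that $P^*$ is obtained by \emph{rerouting $P$ onto $\mathcal Q$}.

For the rest of this subsection, let $\delta=\epsilon/(2R)$. A \emph{demand} is a pair $D=(F,t)$ such that $F$ is a failure set and $t\neq s$ is reachable from $s$ in $G-F$. There are at most $2^R$ demands, and we may assume that there is at least one. Algorithm~\ref{alg:aspt} keeps, for each demand, a path $P_D$ from $s$ to $t$ that avoids $F$.

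\begin{algorithm}[ht]
\caption{Construction of the $f$-FT $(1+\epsilon)$-ASPT.}\label{alg:aspt}
\DontPrintSemicolon
$H\gets(V,\emptyset)$\;
\lForEach{demand $D=(F,t)$}{$P_D\gets$ a shortest path from $s$ to $t$ in $G-F$}
\For{$r=0,\dots,R-1$}{
draw $2^r$ demands uniformly and independently\;
$\mathcal Q\gets$ the current paths of the drawn demands\;
add the paths of $\mathcal Q$ to $H$\;
\lForEach{demand $D$}{reroute $P_D$ onto $\mathcal Q$}
}
add the paths of all the demands to $H$\label{ln:final}\;
\Return $H$
\end{algorithm}

\begin{proposition}\label{prop:stretch}
Algorithm~\ref{alg:aspt} always returns an $f$-FT $(1+\epsilon)$-ASPT.
\end{proposition}
\begin{proof}
The final path of a demand $(F,t)$ lies in $H-F$. By Lemma~\ref{lem:reroute}, its length exceeds $d_{G-F}(s,t)$ by a factor of at most $(1+\delta)^R\le e^{\epsilon/2}\le1+\epsilon$.
\end{proof}

To bound the size we use a standard symmetry argument (see \cite{GW01}).

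\begin{lemma}\label{lem:symmetry}
Let $X_0,\dots,X_N$ be independent and identically distributed. Suppose that one fixed rule declares an index $a$ \emph{bad} or not by looking only at $X_a$ and at the multiset $\{X_b:b\ne a\}$. If there are never more than $\gamma$ bad indices, then $0$ is bad with probability at most $\gamma/(N+1)$.
\end{lemma}
\begin{proof}
The $N+1$ indices are bad with the same probability, and these probabilities add up to at most $\gamma$.
\end{proof}

For a vertex $z$, let $p_r(z)$ be the fraction of the demands whose path enters $z$ through a missing edge at the start of round $r$. We define $p_R(z)$ in the same way, just before line~\ref{ln:final}.

\begin{lemma}\label{lem:decay}
For every vertex $z$ and every $0\le r\le R$, we have $\E[p_r(z)]\le 2g(f)/2^r$.
\end{lemma}
\begin{proof}
The bound is clear for $r=0$, and no path enters $s$. Let $z\neq s$, and condition on the state at the start of a round $r<R$. Let $X_1,\dots,X_N$, with $N=2^r$, be the demands drawn in this round. Let $X_0$ be one more independent uniform demand. Write $F_a$ and $P_a$ for the failure set of $X_a$ and for its path at the start of the round.

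Call $a\in\{0,\dots,N\}$ bad if $z$ lies on $P_a$ and is not covered by $\{P_b:b\ne a\}$. The routes $(P_a[s,z],F_a)$ of the bad indices are independent. By Lemma~\ref{lem:switch} there are at most $g(f)$ of them. If the path of $X_0$ enters $z$ through a missing edge after the round, then $0$ is bad by Lemma~\ref{lem:reroute}. Lemma~\ref{lem:symmetry} now gives
\[
\E[p_{r+1}(z)]\le \frac{g(f)}{2^r+1}\le\frac{2g(f)}{2^{r+1}}.\qedhere
\]
\end{proof}

We can now prove the first of our results.

\begin{theorem}\label{thm:aspt}
Every directed or undirected $n$-vertex graph with weights in $[1,W]$ and a source $s$ has an $f$-FT $(1+\epsilon)$-ASPT of size $n\cdot\big(\frac{f\log(nW)}{\epsilon}\big)^{O(f)}$, which can be computed in $n^{O(f)}$ expected time. More precisely, in a directed graph every vertex has expected in-degree at most $2(R+1)g(f)$ in the output of Algorithm~\ref{alg:aspt}.
\end{theorem}
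\begin{proof}
The expected number of new edges entering $z$ that are added in round $r$ is at most $2^r\,\E[p_r(z)]\le2g(f)$. Line~\ref{ln:final} adds at most $2^Rp_R(z)$ such edges, which is again at most $2g(f)$ in expectation. This gives the bound on the in-degree. The size bound follows from $R=O(f\log n)$ and $B=O(\epsilon^{-1}f\log n\log(nW))$.

One execution takes $n^{O(f)}$ time and is correct by Proposition~\ref{prop:stretch}. We repeat it until the size is at most $4n(R+1)g(f)$, which happens with probability at least $1/2$ in each attempt.

If $G$ is undirected, we replace every edge by two opposite arcs, run the algorithm with $2f$ in place of $f$, and keep an edge whenever one of its arcs is kept.
\end{proof}

For a directed graph and constant $f$, the size is $O\big(\epsilon^{-(f+1)}\,n\log^{f+2}n\,\log^{f+1}(nW)\big)$.

\subsection{Undirected graphs with arbitrary weights}
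In this subsection $G$ is undirected, its weights are arbitrary non-negative reals, and only edges fail. We treat each distance scale separately and contract the parts of the graph that are negligible at that scale. This is a familiar way of removing $W$ (see, e.g., \cite{RTZ08}), but here a contracted part must remain connected after the failures.

Compute a minimum spanning forest of $G$, delete its edges, and repeat until $f+1$ forests have been found. Let $H_{\mathrm{F}}$ be their union, which has at most $(f+1)n$ edges. Such iterated forests are also used, with different weights, in \cite{BGLP16multi}. For $\tau>0$, write $u\sim_\tau v$ if $u$ and $v$ are connected by edges of weight at most $\tau$ in $G-F$, for every set $F$ of at most $f$ edges. This is an equivalence relation, and it becomes coarser as $\tau$ grows. Let $\kappa(\tau)$ be its number of classes.

\begin{lemma}\label{lem:forests}
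Let $F$ be a set of at most $f$ edges.
\begin{enumerate}
\item[(i)] If an edge $e=(u,v)$ is not in $H_{\mathrm F}$, then $H_{\mathrm F}-F$ contains a path from $u$ to $v$ whose edges have weight at most $w(e)$.
\item[(ii)] If $u\sim_\tau v$, then $d_{H_{\mathrm F}-F}(u,v)\le n\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
By minimality, each of the $f+1$ edge-disjoint forests contains a path as in (i), and one of these paths avoids $F$. For (ii), take a path in $G-F$ whose edges have weight at most $\tau$, apply (i) to its edges outside $H_{\mathrm F}$, and remove cycles.
\end{proof}

\begin{theorem}\label{thm:undirected}
Every undirected $n$-vertex graph with non-negative real weights and a source $s$ has an $f$-EFT $(1+\epsilon)$-ASPT of size $n\cdot\big(\frac{f\log n}{\epsilon}\big)^{O(f)}$, which can be computed in $n^{O(f)}$ expected time for fixed $\epsilon$.
\end{theorem}
\begin{proof}
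Let $\mu=\lceil\log(8n^2/\epsilon)\rceil$, and let $\tau_j=2^{j-\mu}$ for $j\in\mathbb Z$. The multigraph $G_j$ has the classes of $\sim_{\tau_j}$ as its vertices and the class of $s$ as its source. Every edge $e$ of $G$ that joins two different classes and has $w(e)\le2^j$ becomes an edge of $G_j$, of weight $w(e)+n\tau_j$. After rescaling, these weights lie in $[1,2^\mu]$. If all the edges of $G_j$ belong to $H_{\mathrm F}$, let $H_j=G_j$. Otherwise, let $H_j$ be the $f$-EFT $(1+\epsilon/3)$-ASPT of $G_j$ given by one execution of Algorithm~\ref{alg:aspt}, adapted to undirected graphs as above. Let $H$ consist of $H_{\mathrm F}$ and of the edges of all the $H_j$.

We first bound the stretch. Let $d=d_{G-F}(s,t)$ be finite. If $d=0$, then $d_{H-F}(s,t)=0$ by Lemma~\ref{lem:forests}(i). Otherwise choose $j$ with $2^{j-1}<d\le2^j$, so that $n^2\tau_j\le\epsilon d/4$. A shortest path in $G-F$ induces a walk in $G_j-F$ of length at most $d+(n-1)n\tau_j$. Hence $H_j-F$ has a path between the classes of $s$ and $t$ that is at most $1+\epsilon/3$ times as long. By Lemma~\ref{lem:forests}(ii), we can cross each class on this path in $H-F$ at cost at most $n\tau_j$. The increased edge weights pay for all the crossings but one. Therefore
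\[
d_{H-F}(s,t)\le\Big(1+\frac\epsilon3\Big)(d+n^2\tau_j)\le\Big(1+\frac\epsilon3\Big)\Big(1+\frac\epsilon4\Big)d\le(1+\epsilon)d .
\]

We turn to the size. Call a vertex of $G_j$ \emph{merging} if it is a proper subset of a class of $\sim_{2^j}$. There are at most $2(\kappa(2^{j-\mu})-\kappa(2^j))$ merging vertices in $G_j$. The sum of these quantities over all $j$ telescopes to at most $2\mu n$. By Lemma~\ref{lem:forests}(i), both endpoints of an edge of $G_j$ outside $H_{\mathrm F}$ are merging. By Theorem~\ref{thm:aspt}, the expected number of selected arcs entering any one of them is $\big(\frac{f\log(n2^\mu)}{\epsilon}\big)^{O(f)}=\big(\frac{f\log n}{\epsilon}\big)^{O(f)}$. This bounds the expected size of $H$. At most $\mu n$ scales need any computation, and we repeat the construction until the size is at most twice the bound on its expectation.
\end{proof}

\section{The \texorpdfstring{$f$-FT $(2k+\epsilon)$}{f-FT (2k+epsilon)}-roundtrip spanner}
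We return to directed graphs with weights in $[1,W]$ and fix an integer $1\le k\le\log n$. As in fault-free spanner constructions \cite{BS07,RTZ08}, we connect each pair through a \emph{center}, taken from one of $k$ nested sets of decreasing size. Paths through a vertex may now come from different centers, so Lemma~\ref{lem:switch} does not apply to them directly. We will show that either the rounds of the previous section make progress, or the pair finds many centers nearby and can move on to the next set.

In this section we set
\[
\delta=\frac{\epsilon}{4k^2(R+1)},\qquad \theta=(1+\delta)^{R+1},\qquad K=\lceil(R+1)n^{1/k}\rceil ,
\]
and $B$ and $g$ refer to this value of $\delta$.

\subsection{The construction algorithm}
A \emph{demand} is now a pair $D=(F,\{u,v\})$ such that $F$ is a failure set, $u\ne v$, and $\rt_{G-F}(u,v)$ is finite. Let $C_D$ be the closed walk formed by a shortest path from $u$ to $v$ and a shortest path from $v$ to $u$ in $G-F$. We split the demands into at most $B$ groups according to the level of $C_D$. We build a subgraph for each group and return the union of these subgraphs.

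Fix a group, and choose $L$ such that $w(C_D)\le L\le(1+\delta)w(C_D)$ for all its demands. The subgraph $H$ of the group is initially empty, and it only grows. For a subgraph $X$ and a demand $D$ with failure set $F$, we write
\[
X\langle D\rangle=(X\cup C_D)-F .
\]
Let $\rho_1=L$ and $\rho_{i+1}=\theta\rho_i+L$, so that $\rho_i\le i\,\theta^{i-1}L$.

The algorithm works in phases. Phase $i$ receives a set $A_i\subseteq V$ and a set of \emph{open} demands, which satisfy the following invariant.

\begin{quote}
(I) Every open demand $D=(F,\{u,v\})$ has a center $c_D\in A_i$ such that $\rt_{H\langle D\rangle}(c_D,y)\le\rho_i$ for both $y\in\{u,v\}$.
\end{quote}

At first $A_1=V$, all the demands of the group are open, and $c_D$ is either of the two endpoints. The algorithm stops when no demand is open.

In phase $i$, every open demand has two \emph{tours} $(D,y)$, one for each $y\in\{u,v\}$. A phase has at most $n^{3f+2}\le2^R$ tours. A tour keeps an \emph{outward} path from $c_D$ to $y$ and a \emph{return} path from $y$ to $c_D$; both are trivial if $y=c_D$. We say that $D$ is \emph{crowded} if, for some vertex $z$ of $C_D$, the set
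\[
\Gamma_H(D,z)=\{c\in A_i:\rt_{H\langle D\rangle}(z,c)\le\theta\rho_i\}
\]
has at least $K$ members. Algorithm~\ref{alg:phase} describes the phase. A tour is \emph{active} when its demand is. Return paths are rerouted by applying Lemma~\ref{lem:reroute} with all the edges reversed.

\begin{algorithm}[ht]
\caption{Phase $i$ of the construction of the roundtrip spanner.}\label{alg:phase}
\DontPrintSemicolon
make every open demand active\;
\lForEach{tour $(D,y)$}{choose its two paths as shortest paths in $H\langle D\rangle$}
\For{$r=0,\dots,R-1$}{
draw $2^r$ tours uniformly and independently from all the tours of the phase\;
$\mathcal Q,\mathcal Q'\gets$ the outward paths and the return paths of the drawn active tours\;
add the paths of $\mathcal Q$ and $\mathcal Q'$ to $H$\;
make every crowded demand inactive\;
\lForEach{active tour}{reroute its outward path onto $\mathcal Q$ and its return path onto $\mathcal Q'$}
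}
add the paths of all the active tours to $H$, and close the active demands\label{ln:close}\;
choose $A_{i+1}$ and new centers for the inactive demands, as in Lemma~\ref{lem:centers}\;
\end{algorithm}

Rerouting introduces no new missing edges. Hence invariant (I) and Lemma~\ref{lem:reroute} give the following statement, in which the start of round $R$ means the moment just before line~\ref{ln:close}.

\begin{proposition}\label{prop:tours}
At the start of round $r$ of phase $i$, the two paths of an active tour $(D,y)$ lie in $H\langle D\rangle$ and have total length at most $(1+\delta)^r\rho_i$. In particular, all their missing edges belong to $C_D$.
\end{proposition}

\begin{lemma}\label{lem:centers}
If phase $i$ ends with some inactive demands, then we can choose $A_{i+1}\subseteq A_i$ with $|A_{i+1}|\le n^{-1/k}|A_i|$, and new centers for these demands, so that (I) holds for phase $i+1$.
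\end{lemma}
\begin{proof}
Since $H$ only grows, every inactive demand $D$ is still crowded. Fix a vertex $z_D$ of $C_D$ with $|\Gamma_H(D,z_D)|\ge K$; in particular $|A_i|\ge K$. We hit these sets greedily. Each chosen vertex of $A_i$ hits at least a fraction $K/|A_i|$ of the remaining sets. There are at most $2^R$ sets and $2^Re^{-R}<1$, so we choose at most
\[
\lceil R|A_i|/K\rceil\le(R+1)|A_i|/K\le n^{-1/k}|A_i|
\]
vertices. They form $A_{i+1}$. The new center of $D$ is any $c\in A_{i+1}\cap\Gamma_H(D,z_D)$. Each endpoint $y$ of $D$ lies on $C_D$ together with $z_D$, and so
\[
\rt_{H\langle D\rangle}(c,y)\le\rt_{H\langle D\rangle}(c,z_D)+w(C_D)\le\theta\rho_i+L=\rho_{i+1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rtstretch}
There are at most $k$ phases. At the end, every demand $(F,\{u,v\})$ of the group satisfies $\rt_{H-F}(u,v)\le(2k+\epsilon)\rt_{G-F}(u,v)$.
\end{proposition}
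\begin{proof}
If phase $k$ is reached, then $|A_k|\le n^{1/k}<K$ by Lemma~\ref{lem:centers}. No demand can be crowded in this phase, so all the remaining demands are closed in it.

When a demand $D$ is closed in phase $i\le k$, the four paths of its tours lie in $H-F$. By Proposition~\ref{prop:tours} and the triangle inequality,
\[
\rt_{H-F}(u,v)\le2(1+\delta)^R\rho_i\le2k(1+\delta)^R\theta^{k-1}L\le2k\,\theta^k\,w(C_D).
\]
Finally, $w(C_D)=\rt_{G-F}(u,v)$ and $\theta^k\le e^{\epsilon/(4k)}\le1+\epsilon/(2k)$.
\end{proof}

\subsection{The size of the spanner}
Fix a phase $i$, condition on everything that precedes it, and put $\gamma=2K\,g(f)\,g(2f)$. For $0\le r\le R$, let $p_r(z)$ be the fraction of the tours of the phase that, at the start of round $r$, are active and have an outward path entering $z$ through a missing edge. Define $p'_r(z)$ in the same way for return paths that leave $z$ through a missing edge.

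The next lemma plays the role of Lemma~\ref{lem:decay}. Its proof thins out a family greedily before applying Lemma~\ref{lem:switch}, much as \cite{HSW25} does before applying the anti-isolation lemma.

\begin{lemma}\label{lem:rtdecay}
For every vertex $z$ and every $0\le r\le R$, both $\E[p_r(z)]$ and $\E[p'_r(z)]$ are at most $2\gamma/2^r$.
\end{lemma}
\begin{proof}
Reversing all the edges exchanges outward and return paths and preserves roundtrip distances. So it is enough to consider $p_r(z)$. The case $r=0$ is clear.

Condition on the state at the start of a round $r<R$. Unless we say otherwise, $H$, the paths, and the words ``active'' and ``missing'' refer to this moment. Let $X_1,\dots,X_N$, with $N=2^r$, be the tours drawn in the round, and let $X_0$ be one more independent uniform tour. Write $X_a=(D_a,y_a)$, and denote its failure set, center, outward path, and return path by $F_a$, $c_a$, $P_a$, and $P'_a$. Let $H^a$ be the union of $H$ and of both paths of every active $X_b$ with $b\ne a$. We call $a$ bad if
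\begin{enumerate}
\item[(a)] $X_a$ is active and $P_a$ enters $z$ through a missing edge;
\item[(b)] the vertex $z$ of $P_a$ is not covered by $\{P_b: b\ne a,\ X_b\text{ active}\}$;
\item[(c)] $|\Gamma_{H^a}(D_a,z)|<K$.
\end{enumerate}

Suppose that $X_0$ is counted in $p_{r+1}(z)$. Then (a) and (b) hold for the index $0$ by Lemma~\ref{lem:reroute}, and $z$ lies on $C_{D_0}$ by Proposition~\ref{prop:tours}. The subgraph after the round is $H^0$, and $D_0$ has remained active, so (c) holds too. By Lemma~\ref{lem:symmetry}, it remains to show that there are at most $\gamma$ bad indices.

Consider the bad indices that have a given center $c$. By (a) and (b), their routes $(P_a[c,z],F_a)$ form an independent family. By Lemma~\ref{lem:switch} there are at most $g(f)$ of them. Let $I$ contain one bad index for each center that occurs.

Draw an arrow from $a\in I$ to $b\in I\setminus\{a\}$ if $c_b\in\Gamma_{H^a}(D_a,z)$. By (c), fewer than $K$ arrows leave each index. Hence every nonempty subset of $I$ contains an index incident to fewer than $2K$ arrows within the subset. By repeatedly selecting such an index and deleting it along with its neighbors, we find a set $I'\subseteq I$ with $|I'|\ge|I|/(2K)$ that spans no arrow. We will show that $|I'|\le g(2f)$, which completes the proof.

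Let $\widehat G$ consist of two copies $G^{(1)}$ and $G^{(2)}$ of $G$, and of an edge $(x^{(1)},x^{(2)})$ of weight $0$ for every vertex $x$. For $a\in I'$, let $\Lambda_a$ be the following walk from $z^{(1)}$ to $z^{(2)}$: it follows $P_a[z,y_a]\circ P'_a$ in $G^{(1)}$, changes copy at $c_a$, and then follows $P_a[c_a,z]$ in $G^{(2)}$. Its length is $w(P_a)+w(P'_a)\le2nW$, and its last edge has weight at least $1$. It avoids the set $\widehat F_a$ formed by both copies of the elements of $F_a$, and $|\widehat F_a|\le2f$. By Lemma~\ref{lem:switch}, it suffices to check that the routes $(\Lambda_a,\widehat F_a)_{a\in I'}$ are independent.

Suppose that $\Lambda_b$ serves $(\Lambda_a,\widehat F_a)$ for distinct $a,b\in I'$, and consider the common first vertex of the two suffixes. If it lies in $G^{(2)}$, then they are copies of suffixes of $P_a[c_a,z]$ and $P_b[c_b,z]$. This contradicts (b).

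If it lies in $G^{(1)}$, then the suffix of $\Lambda_b$ changes copy at $c_b$. Substitute it for the suffix of $\Lambda_a$ and project the result onto $G$. We obtain a closed walk through $z$ and $c_b$ that avoids $F_a$. The edges taken from $\Lambda_a$ lie in $H\cup C_{D_a}$, and those taken from $\Lambda_b$ lie in $H^a$. So the closed walk is contained in $H^a\langle D_a\rangle$. By Proposition~\ref{prop:tours}, its length is at most
\[
(1+\delta)\,w(\Lambda_a)\le(1+\delta)^{r+1}\rho_i\le\theta\rho_i .
\]
Thus there is an arrow from $a$ to $b$, contrary to the choice of $I'$.
\end{proof}

Adding up the contributions of all rounds, phases, and groups gives our second result.

\begin{theorem}\label{thm:roundtrip}
Let $1\le k\le\log n$ be an integer. Every directed $n$-vertex graph with weights in $[1,W]$ has an $f$-FT $(2k+\epsilon)$-roundtrip spanner of size $n^{1+1/k}\cdot\big(\frac{f\log(nW)}{\epsilon}\big)^{O(f)}$, which can be computed in $n^{O(f)}$ expected time.
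\end{theorem}
\begin{proof}
The stretch is given by Proposition~\ref{prop:rtstretch}. Charge each new edge of an outward path to its head, and each new edge of a return path to its tail. By Lemma~\ref{lem:rtdecay}, the expected charge of a vertex $z$ in round $r$ is at most $2^r\,\E[p_r(z)+p'_r(z)]\le4\gamma$. The same holds for line~\ref{ln:close}, because a phase has at most $2^R$ tours. Over all the groups and phases, the expected size is therefore at most
\[
B\cdot k\cdot(R+1)\cdot4\gamma n=8Bk(R+1)\,K\,g(f)\,g(2f)\cdot n .
\]
Since $k\le\log n$, $K=O(n^{1/k}f\log n)$, and $B=O(\epsilon^{-1}k^2f\log n\log(nW))$, this is the stated bound. There are $n^{O(f)}$ nonempty groups, and each is processed in $n^{O(f)}$ time. As before, we repeat the construction until the size is at most twice the above quantity.
\end{proof}

\section{Lower bounds on the size of ASPTs and roundtrip spanners}\label{sec:lower}
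For roundtrip spanners the usual girth argument applies. Erd\H{o}s's girth conjecture \cite{Erd64} states that, for every fixed $k$, there are $n$-vertex graphs with $\Omega(n^{1+1/k})$ edges and no cycle of length at most $2k+1$. Replace each edge of such a graph by two opposite arcs of weight $1$. If both arcs are removed, the roundtrip distance between their endpoints grows by a factor of at least $2k+1$. So, under the conjecture and for $\epsilon<1$, the factor $n^{1+1/k}$ in Theorem~\ref{thm:roundtrip} is needed even without failures.

For ASPTs of directed graphs, the known lower bounds are $\Omega(2^fn)$ for reachability \cite{BCR18} and $\Omega(\epsilon^{-1}n\log W)$ for one failure \cite{BCHR20}. We observe that the two obstructions can be combined, so that the factors multiply.

\begin{theorem}\label{thm:lower}
Let $1\le f\le\log n-1$, $W\ge n^2$, and $0<\epsilon\le1$. There is a directed $n$-vertex graph with weights in $[1,W]$ in which every $f$-EFT $(1+\epsilon)$-ASPT has $\Omega\big(\min\{n^2,\,2^f\epsilon^{-1}n\log W\}\big)$ edges.
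\end{theorem}
\begin{proof}
Let $\eta=\min\big\{\lfloor n/2^{f+1}\rfloor,\ \lceil\log_{1+2\epsilon}(W/n)\rceil\big\}\ge1$. The graph consists of:
\begin{itemize}
\item a complete binary tree of depth $f-1$ rooted at $s$, whose edges have weight $1$ and point away from $s$;
\item for each of its $2^{f-1}$ leaves, a directed path $u_1,\dots,u_\eta$ with edges of weight $1$, where $u_1$ is the leaf;
\item a set $Z$ formed by all the remaining vertices;
\item an edge of weight $n(1+2\epsilon)^{\eta-j}-(f+j-2)$ from the vertex $u_j$ of every path to every $z\in Z$.
\end{itemize}
The tree and the paths have fewer than $2^f\eta\le n/2$ vertices. Hence $|Z|\ge n/2$, and the distance $f+j-2$ from $s$ to $u_j$ is less than $n/2$. Together with $n(1+2\epsilon)^{\eta-1}\le W$, this shows that all the weights lie in $[1,W]$.

Fix an edge $(u_j,z)$ with $z\in Z$. Let $F$ contain the $f-1$ tree edges that branch off the tree path from $s$ to $u_1$, and also the edge $(u_j,u_{j+1})$ if $j<\eta$. Every path from $s$ to $z$ in $G-F$ ends with an edge $(u_h,z)$ with $h\le j$, and it has length $n(1+2\epsilon)^{\eta-h}$. Only the path with $h=j$ is within a factor $1+\epsilon$ of the distance. So every $f$-EFT $(1+\epsilon)$-ASPT contains all the $2^{f-1}\eta|Z|$ edges that enter $Z$. The claim follows because $W\ge n^2$ implies $\log_{1+2\epsilon}(W/n)=\Omega(\epsilon^{-1}\log W)$.
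\end{proof}

\end{document}
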